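\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cU}{\mathcal U}
\newcommand{\cI}{\mathcal I}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbP}{\mathbb P_p}
\newcommand{\hull}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\title{Universality classes for the bootstrap percolation second term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In bootstrap percolation on $\bbZ^2$ with initial density $p\to0$, the second term of the logarithm of the infection time $\tau$ has so far been determined one model at a time. We determine it for every rotation-invariant model governed by the rectangles process, a class containing the two-neighbour, modified and Frob\"ose models. We show that, for an integer $k$ depending on the model, $\pi^2/(3k(k+1)p)-\log\tau$ has one of the three forms
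\[\frac{\lambda_2+o(1)}{\sqrt p},\qquad \frac{(\lambda_2+o(1))\log(1/p)}{\sqrt p},\qquad \Theta\left(p^{-\beta}\right),\]
and that a deterministic extremal problem decides which. In the first two cases $\lambda_2$ is explicit and contains the universal factor $\sqrt{2+\sqrt2}$, the largest root of the matching polynomial of the four-cycle. In the third case $\beta$ is rational, and every rational number in $(1/2,1)$ occurs.
\end{abstract}

\section{Introduction}
\emph{Bootstrap percolation} on $\bbZ^2$ is specified by an \emph{update family} $\cU$, that is, a finite collection of finite nonempty subsets of $\bbZ^2\setminus\{0\}$ called \emph{rules}. Starting from a set $A=A_0$ of \emph{infected} sites, one defines
\[A_{t+1}=A_t\cup\{x:x+U\subset A_t\text{ for some }U\in\cU\},\qquad [A]=\bigcup_{t\ge0}A_t,\qquad\tau=\min\{t:0\in A_t\}.\]
Under $\bbP$ each site belongs to $A$ independently with probability $p$. Statements about the \emph{infection time} $\tau$ are meant to hold with high probability as $p\to0$. In the \emph{two-neighbour} model any two nearest neighbours of the origin form a rule. The \emph{modified} model keeps only the non-opposite pairs. In the \emph{Frob\"ose} model three corners of a unit square infect the fourth.

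Following Aizenman and Lebowitz \cite{AL}, Holroyd \cite{Hol} showed that $p\log\tau$ converges for these models. The convergence is slow \cite{GH}, which accounts for a long disagreement with simulations and has made the second term a central object. For the two-neighbour model it has order $p^{-1/2}$ \cite{GH,GHM,HM}. Hartarsky \cite{Har} discovered that for the modified model it is larger by at least a logarithmic factor. Hartarsky and Teixeira \cite{HT} for the Frob\"ose model, and very recently Hartarsky, Maura and Teixeira \cite{HMT} for the modified one, proved respectively
\begin{equation}\label{eq:known}
\log\tau=\frac{\pi^2}{6p}-\frac{\pi\sqrt{2+\sqrt2}+o(1)}{\sqrt p},\qquad
\log\tau=\frac{\pi^2}{6p}-\frac{\sqrt{2+\sqrt2}+o(1)}{2}\cdot\frac{\log(1/p)}{\sqrt p}.
\end{equation}
A constant for the two-neighbour model is also given in \cite{HT}, with one of the two bounds treated in detail by means of a table of 221 transitions.

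The first term is understood much more generally. Its order is known for all critical families \cite{BDMS}, and a sharp constant exists for a large class of isotropic ones \cite{DCH}. The question of whether the second term also admits a universal description, at least for part of the isotropic class, was raised in \cite{Har}, where the logarithm in the modified model was taken as evidence to the contrary. We give such a description for the following class. Write $\hull X$ for the smallest axis-parallel rectangle of sites containing $X$.

\begin{definition}[Rectangular family]\label{def:rect}
An update family is \emph{rectangular} if it is invariant under rotation by $\pi/2$ and $[X]=\hull X$ whenever $X$ is a rule or a finite connected set.
\end{definition}

For these families the closure is computed by the rectangles process of \cite{AL}. They include the three models above, and their rules may have any size and range. All of them have the four axis directions as stable directions, each of difficulty one, so the classification of \cite{BDMS} does not distinguish between them.

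We need three parameters. Let $\bbH=\{x\in\bbZ^2:x_1\le0\}$ and $\bbQ=\{x\in\bbZ^2:x_1\le 0,x_2\le0\}$. The \emph{reach} $k$ and the \emph{corner set} $\Gamma$ describe what one site can do:
\begin{align*}
k&=\max\{d\ge1:[\bbH\cup\{(d,0)\}]=\bbH+(d,0)\},\\
\Gamma&=\left\{(d,d')\in\{1,\dots,k\}^2:[\bbQ\cup\{(d,d')\}]=\bbQ+(d,d')\right\}.
\end{align*}
The \emph{density} $\kappa$ describes what several sites can do. It is the infimum, over finite $Z\subset\bbZ^2$ and integers $a,b\ge0$, of the ratios
\begin{equation}\label{eq:kappa}
\begin{aligned}
&\frac{|Z|}{(a+b)/k}&&\text{with }[\bbQ\cup Z]\supset\bbQ+(a,b)\text{ and }a+b>0,\\
&\frac{|Z|-1}{a/k-1}&&\text{with }[\bbH\cup Z]\supset\bbH+(a,0)\text{ and }a>k.
\end{aligned}
\end{equation}
Finally, for $z>0$ let $s=s(z)>0$ solve $(e^z-1)(s+\dots+s^k)=1$, and set
\begin{equation}\label{eq:w}
\alpha_d(z)=\frac{s^{k+1}+\dots+s^{k+d}}{s+2s^2+\dots+ks^k},\qquad w(z)=\sum_{d=1}^k\alpha_d(z)+\sum_{(d,d')\in\Gamma}\alpha_d(z)\alpha_{d'}(z).
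\end{equation}

\begin{theorem}\label{th:main}
For every rectangular family, $\kappa$ is a positive rational number, and
\[\Delta=\frac{\pi^2}{3k(k+1)p}-\log\tau\]
satisfies the following with high probability.
\begin{enumerate}
\item[\textup{(i)}] If $\kappa>1/2$, then $\displaystyle\Delta=(1+o(1))\frac{\sqrt{2+\sqrt2}}{\sqrt p}\int_0^\infty\sqrt{w(z)}\,dz$, and the integral is finite.
\item[\textup{(ii)}] If $\kappa=1/2$ and $(k,k)\in\Gamma$, then $\displaystyle\Delta=(1+o(1))\frac{\sqrt{2+\sqrt2}}{2k}\cdot\frac{\log(1/p)}{\sqrt p}$.
\item[\textup{(iii)}] In all other cases $\Delta=\Theta(p^{\kappa-1})$.
\end{enumerate}
\end{theorem}

The third class shows that even the exponent of the second term is not determined by the first.

\begin{theorem}\label{th:examples}
For every rational $\beta\in(1/2,1)$ there is a rectangular family such that, with high probability, $\log\tau=\pi^2/(6p)-\Theta(p^{-\beta})$.
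\end{theorem}

The Frob\"ose and modified models belong to classes (i) and (ii) respectively, and Theorem~\ref{th:main} gives both formulas in Eq.~\eqref{eq:known}, although without the finer error terms of \cite{HT,HMT}. The two-neighbour model belongs to class (i), and its constant is
\begin{equation}\label{eq:2n}
\sqrt{2+\sqrt2}\int_0^1\frac{\sqrt{3-u}}{1-u+u^2}\,du\approx3.5273.
\end{equation}
This is half of the value $7.0545$ printed in the arXiv version of \cite{HT} available to us. We have not traced the origin of the factor $2$. These examples are worked out in Section~\ref{sec:examples}. We leave open the existence of a limiting constant in class (iii), as well as the case of isotropic families that are not rectangular.

\section{Heuristics}
Consider an infected square of side $z/p$. A side advances as long as one of the next $k$ lines contains an infection, and the cost of this plain growth gives the first term. Call a side \emph{blocked} if these lines are empty. As its neighbours advance, a blocked side gets longer, and a newly exposed site may release it. Relative to plain growth, the product of the rates of blocking and release turns out to be $pw(z)$. The two sums in Eq.~\eqref{eq:w} correspond to release from a side and from a corner.

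Suppose that each added line gains a factor $e^\xi$ over plain growth, and let $f(S)$ be the suitably normalised value of having the set $S$ of sides blocked. Advancing a side $u\notin S$ leads to
\[\xi f(S)=f(S\cup\{u\})+pw\sum_{v\in S,\,v\sim u}f(S\setminus\{v\}),\]
where $\sim$ denotes adjacency of sides. This is the recursion for the matching polynomial \cite{HL} of the four-cycle. Growth stops when all four sides are blocked, so $\xi^4-4pw\xi^2+2(pw)^2=0$ and $\xi=\sqrt{(2+\sqrt2)pw}$. The integral of $\xi$ diverges at small scales exactly when $(k,k)\in\Gamma$. For $k=1$ this is the mechanism found in \cite{Har}.

Groups of several sites matter only for smaller squares. At side length $\ell\ll1/p$ plain growth costs about $\ell p$ for every $k$ lines, and the best group beats this when $\ell\ll p^{\kappa-1}$. This yields a gain of order $p^{\kappa-1}$, as observed for the modified model in \cite{GH}.

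The main task is to show that nothing else helps. We first shrink arbitrary groups to groups of bounded size, which proves that $\kappa$ is rational and controls their entropy. We then use the matching polynomial as a supersolution. The frames of empty sites we use, and the separation of local growth from merges of two large rectangles, come from the locality approach of \cite{HT,HMT}. Trees of merges are also counted, in a different way, in \cite{HMT}. The cost functional and its subadditivity are due to Holroyd \cite{Hol}.

\section{Preliminaries}
Fix a rectangular family and $\eps\in(0,1/2)$. The positive constants $c,C$ may depend on both and may change from line to line, and $p$ is always small enough. Set
\[q=-\log(1-p),\quad \lambda=\frac{\pi^2}{3k(k+1)},\quad\theta=\min(\kappa,2/3),\quad M=p^{\theta-1},\quad L=\lceil\log^2(1/p)\rceil,\]
\[I(x,y)=\sqrt{\frac{2+\sqrt2}{p}}\int_x^y\sqrt{w(z)}\,dz.\]
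We will prove the following two bounds.

\begin{proposition}[Fast infection]\label{prop:fast}
With high probability $\Delta\ge(1-\eps)I(p^{1/2-\eps},1/\eps)$. If $\kappa\le1/2$, then also $\Delta\ge cM$ with high probability.
\end{proposition}

\begin{proposition}[Slow infection]\label{prop:slow}
With high probability $\Delta\le(1+4\eps)I(p^\theta,\infty)+CM$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The statement about $\kappa$ is part of Proposition~\ref{prop:few} below. The function $w$ decays exponentially at infinity, and $\alpha_d\sim z^{-d/k}/k$ as $z\to0$. If $(k,k)\notin\Gamma$, then $\sqrt w$ is therefore integrable. If $(k,k)\in\Gamma$, then $\kappa\le1/2$ and $\sqrt w\sim1/(kz)$. In case (i) we have $M=o(p^{-1/2})$ and in case (ii) we have $M=p^{-1/2}$, so both follow by letting $\eps\to0$. In case (iii) we have $\theta=\kappa\le 1/2$ and $I(p^\theta,\infty)=O(M)$.
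\end{proof}

We next set up the rectangles process. For a rectangle $R$ of dimensions $a\times b$ let $\phi(R)=a+b$, and let $\cI(R)$ be the event that $[A\cap R]=R$. Fix $r\ge2$ such that every rule fits in an $r\times r$ square. A \emph{pattern} is a translate of a rule or a pair of adjacent sites.

\begin{definition}[Merges and moves]
Rectangles $R_1,\dots,R_n$ with $2\le n\le r^2$ \emph{merge} into $\hull{\bigcup R_i}$ if none of them contains all the others and some pattern contained in $\bigcup R_i$ meets each of them. A \emph{tree} is a rooted tree of rectangles whose leaves are distinct single sites and in which the children of each internal node merge into it. A \emph{move} from $R$ is a merge of $R$ with the roots of some trees with disjoint sets of leaves. The \emph{leaves} of the move are the leaves of these trees, and its \emph{gain} $\sigma$ is $1/k$ times the number of rows and columns added to $R$. Here $R$ may also be a quadrant or a half-plane.
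\end{definition}

By Definition~\ref{def:rect}, each rule $U$ satisfies $0\in\hull U$, so rectangles are equal to their closure. In a merge with pattern $X$ the set $\hull X\cup\bigcup R_i$ is connected, so $[\bigcup R_i]=\hull{\bigcup R_i}$. The \emph{rectangles process} starts from finitely many rectangles and performs merges while it can, discarding any rectangle contained in another. It ends with the connected components of the closure. In particular, $\cI(R)$ holds if and only if $R$ is the root of a tree with leaves in $A$.

Each dimension of a merged rectangle is at most $r$ plus the sum of the corresponding dimensions of its children. Hence a tree with $j$ leaves has dimensions at most $2rj$, a move with $j$ leaves adds at most $6rj$ lines, and $\kappa>0$.

\begin{proposition}[Small groups]\label{prop:few}
The infimum defining $\kappa$ is attained. If $\phi(D)\le2L^3$, then
\begin{equation}\label{eq:small}
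\bbP(\cI(D))\le p^{-C}(Cp^\theta)^{\phi(D)/k}.
\end{equation}
Moreover, there is a constant $r_1$ such that, for every rectangle $R$, the sum of $p^j$ over the moves from $R$ with gain $\sigma$ and $j\in[2,r^2L^2]$ leaves is at most
\begin{enumerate}
\item[\textup{(a)}] $Cb\min(p^2,p(Cp^\theta)^{\sigma-1})$ for the moves advancing only a given side, of length $b$;
\item[\textup{(b)}] $C\min(p^2,(Cp^\theta)^\sigma)$ for the moves advancing exactly two adjacent sides;
\item[\textup{(c)}] $C\phi(R)p^6(Cp^\theta)^\sigma$ for the moves advancing two opposite sides, and possibly others, when the dimension of $R$ between these two sides is at least $r_1$.
\end{enumerate}
\end{proposition}

Moves with one leaf are described explicitly. For a side $u$ of $R$, \emph{line $i$} of $u$ is the translate of $u$ by $i$ steps outwards.

\begin{definition}[Frames]
The \emph{buffer} $B_u(R)$ is the union of lines $1,\dots,k$ of $u$. The \emph{corner zone} between the top and right sides is the translate of $\Gamma$ by the top right site of $R$. The other corner zones $\Gamma_{uv}(R)$ are defined by rotation. For a set $S$ of sides, the \emph{frame} $F(R,S)$ is the union of $B_u(R)$ for $u\in S$ and of $\Gamma_{uv}(R)$ for adjacent $u,v\in S$.
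\end{definition}

\begin{lemma}[Single sites]\label{lem:single}
A site that merges with $R$ lies in a buffer or a corner zone of $R$. Conversely, if both dimensions of $R$ are at least $r$, then $R$ merges with every site of a corner zone, and with every site of a buffer that is not among the first or last $r$ sites of its line.
\end{lemma}
\begin{proof}
A pattern merging $R$ with $x$ also merges $x$ with any quadrant or half-plane that contains $R$ but not $x$. For the converse, use the patterns that merge $\bbQ$ with a site of $\Gamma$, and translates of the one that merges $\bbH$ with $(k,0)$. They fit in an $r\times r$ square.
\end{proof}

We now collect the analytic facts. Set
\[h(z)=z+\log s(z),\qquad P_i(z)=(1-e^{-z})e^{-(i-1)z},\qquad \pi_i=P_ie^{ih}=(e^z-1)s^i,\qquad m=\sum_{i=1}^ki\pi_i.\]
The definitions of $s$ and $\alpha_d$ give
\begin{equation}\label{eq:identities}
\sum_{i=1}^k\pi_i=1,\qquad \sum_{i=k-d+1}^kP_{i-k+d}\,e^{(d+i)h}=me^{kz}\alpha_d.
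\end{equation}
Implicit differentiation gives $s'/s=-(1+s+\dots+s^k)/m$ and $h'=-\sum_d\alpha_d$. The derivative of $\log\alpha_d$ with respect to $\log s$ lies in $[1,2k]$. Thus $s$, $\alpha_d$, $w$ and $h$ are decreasing and $h$ is convex. Since $s\sim z^{-1/k}$ at $0$ and $s\sim e^{-z}$ at infinity, uniformly in $z>0$ we have
\begin{equation}\label{eq:asymp}
\begin{gathered}
e^{kh}\asymp1+1/z,\qquad h\asymp e^{-kz}\log(2+1/z),\qquad (-1)^ih^{(i)}\asymp(1+1/z)^ie^{-kz}\quad(i=1,2),\\
\alpha_d\asymp e^{dh-kz},\qquad\alpha_d\le s^d,\qquad -h'\le w\le Ch'',\qquad\sum_{d=1}^ks^d+\sum_{(d,d')\in\Gamma}s^{d+d'}\le C(1+w).
\end{gathered}
\end{equation}
Also $zh'\to-1/k$ and $z^2h''\to1/k$ as $z\to0$. For $i=1,2$, the $i$-th derivatives of $\log s$, $\log m$ and $\log w$ are $O((1+1/z)^i)$. Finally, $y=e^{-h}$ is the decreasing function of $x=e^{-z}$ that satisfies $y^k-y^{k+1}=x^k-x^{k+1}$. Holroyd, Liggett and Romik \cite[Theorem 1]{HLR} proved that $\int_0^1(-\log y)\,dx/x=\lambda$ for this function, so $\int_0^\infty h=\lambda$.

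For a smooth, positive, decreasing and convex function $g$, let $W_g$ be the symmetric function with $W_g(a,b)=2\int_0^ag+(b-a)g(a)$ for $a\le b$. We write $W_g(R)=W_g(a,b)$ for an $a\times b$ rectangle. For $a\le b$,
\begin{equation}\label{eq:dW}
\partial_bW_g=g(a),\qquad\partial_aW_g=g(b)-\int_a^b(b-x)g''(x)\,dx.
\end{equation}
It follows that $W_g(a,b)$ is the minimum of $\int(g(y)\,dx+g(x)\,dy)$ over non-decreasing paths from $(0,0)$ to $(a,b)$. The minimum is attained by following the diagonal as long as possible.

For a set $S$ of sides let $\mu_t(S)=\sum(-t)^{|\mathcal M|}$, where the sum is over all collections $\mathcal M$ of disjoint pairs of adjacent sides in $S$. For $u\notin S$,
\begin{equation}\label{eq:matching}
\mu_t(S)=\mu_t(S\cup\{u\})+t\sum_{v\in S,\,v\sim u}\mu_t(S\setminus\{v\}).
\end{equation}
The possible values are $1$, $1-t$, $1-2t$ and, for all four sides, $1-4t+2t^2$. They are all positive for $t<t_*=1/(2+\sqrt2)$. At $t=t_*$ only the last one vanishes.

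\section{Proof of Proposition~\ref{prop:few}}
Fix an integer $r_1\ge4r^2+6k/\theta$. The \emph{type} of an $a\times b$ rectangle is $(\min(a,r_1),\min(b,r_1))$, and its \emph{level} is the sum of these two numbers. A node of a tree is \emph{loose} if it has the same width or the same height as one of its children of type $(r_1,r_1)$. At such a node the other children can slide along a long side, which creates entropy. We first show that loose nodes require extra sites.

Let $\kappa'\in[\kappa,1]$ be the smallest ratio in Eq.~\eqref{eq:kappa} subject to $|Z|\le r^{4r_1+2}$. There are only finitely many such ratios. Given $\vartheta\in[\theta,\kappa']$, the \emph{cost} of a tree with $j$ leaves and $l$ loose nodes is $j-(1-\vartheta)l$. The cost of a move is the sum of the costs of its trees.

\begin{lemma}[Shrinking]\label{lem:shrink}
A tree with root $R$ has cost at least $\vartheta(\phi(R)-2)/k$. A move with gain $\sigma$ has cost at least
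\begin{equation}\label{eq:costs}
1+\vartheta(\sigma-1),\qquad\vartheta\sigma,\qquad\vartheta\sigma+6
\end{equation}
if the sides it advances are as in \textup{(a)}, \textup{(b)}, \textup{(c)} of Proposition~\ref{prop:few} respectively.
\end{lemma}
\begin{proof}
Consider a tree of cost $y$ whose root $R$ has level $n$. Call it \emph{shrinkable} if there are a rectangle $R'\subset R$ of the same type and a set $Z$ such that
\[R'\subset[Z],\qquad|Z|\le r^{2n},\qquad|Z|+\vartheta(\phi(R)-\phi(R'))/k\le y.\]
Placing the bottom left site of $R'$ at the corner of $\bbQ$ gives $|Z|\ge\vartheta(\phi(R')-2)/k$, so a shrinkable tree satisfies the first claim. Since $r_1\ge r$, for any given pattern $X$ we may translate $R'$ and $Z$ so that $R\cap X\subset R'\subset R$.

Consider a move with pattern $X$ whose trees are shrinkable, with roots $R_i$. In case (c) we have $k\sigma\le\sum\phi(R_i)+2r-r_1$, so the cost is at least $\vartheta(\sum\phi(R_i)-2r^2)/k\ge\vartheta\sigma+6$. In cases (a) and (b), replace each $R_i$ by $R_i'\supset R_i\cap X$. The pattern is still covered, and at most $\sum(\phi(R_i)-\phi(R_i'))$ of the added lines are lost. If $k\sigma'$ lines remain, then $\bigcup Z_i$ advances a half-plane in case (a), or a quadrant in case (b), by $k\sigma'$ lines. By the definition of $\kappa'$, the sum $\sum|Z_i|\ge1$ is at least $1+\vartheta(\sigma'-1)$ or $\vartheta\sigma'$ respectively. Thus Eq.~\eqref{eq:costs} holds for this move.

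It remains to show, by induction, that every tree is shrinkable. This is clear for a leaf. Let $R$ have children $R_i$.

Suppose that no child has the type of $R$, so that $R$ is not loose. Position the $R_i'$ as above and take $Z=\bigcup Z_i$ and $R'=\hull{\bigcup R_i'}$. The children have smaller level, so $Z$ is small enough, and $\phi(R)-\phi(R')\le\sum(\phi(R_i)-\phi(R'_i))$. In each coordinate, either no child was shortened or some $R_i'$ has length at least $r_1$. Hence $R'$ has the type of $R$.

Suppose instead that $R_1$ has the type of $R$. If $R$ is loose, choose for $R_1$ the child witnessing this. Regard the merge as a move from $R_1$, of gain $\sigma$. Only dimensions of size at least $r_1$ grow, so one of (a), (b), (c) applies and the cost of the move is at least $\vartheta\sigma$. If $R$ is loose, then (a) or (c) applies and the cost is at least $\vartheta\sigma+1-\vartheta$. In both cases $Z=Z_1$ and $R'=R_1'$ are as required.
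\end{proof}

\begin{lemma}[Counting]\label{lem:count}
Up to translation, there are at most $C^jn^l$ trees with $j$ leaves, $l$ loose nodes and dimensions at most $n$. The number of moves from $R$ with $j$ leaves and $l$ loose nodes in their trees is at most $C^j(2rj)^l$ for moves increasing both dimensions, and at most $C^j(2rj)^lb$ for moves leaving a dimension $b$ unchanged.
\end{lemma}
\begin{proof}
At each internal node call one child with the most leaves \emph{heavy} and the others \emph{light}. Light nodes with between $2^i$ and $2^{i+1}-1$ leaves have disjoint sets of leaves. Hence the product of the numbers of leaves of all light nodes is at most $2^{j\sum_{i\ge0}(i+1)2^{-i}}=16^j$. We may therefore absorb into $C^j$ the choice of the abstract tree and, for the root and each light node, a factor polynomial in its number of leaves.

It remains to specify, from the leaves upwards, the position of each child relative to the pattern. For a light child this is such a polynomial factor. If a side of the heavy child advances, then the pattern is within distance $Cj'$ of that side, where $j'$ is the largest number of leaves of a light sibling. So if both dimensions grow, the position of the heavy child is absorbed too.

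Otherwise there is one more factor, equal to the dimension that does not grow. At a loose node it is at most $n$. At any other node, either it is less than $r_1$, or the growing dimension was less than $r_1$. The latter happens at most $2r_1$ times along a maximal path of heavy children. It thus contributes a polynomial in the number of leaves at the top of the path, which is a light node or the root. For moves, argue in the same way with $R$ in the role of the heavy child of the root.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:few}]
For any finite $Z$, the rectangles process started from $\bbQ$ or $\bbH$ and the sites of $Z$ advances the infinite rectangle by moves with disjoint sets of leaves. Summing Eq.~\eqref{eq:costs} with $\vartheta=\kappa'$ over these moves shows that every ratio in Eq.~\eqref{eq:kappa} is at least $\kappa'$. So $\kappa=\kappa'$.

Now take $\vartheta=\theta$. For $n\le2L^3$ and $y=j-(1-\theta)l$ we have
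\[C^jn^lp^j=(Cp)^y\left(n(Cp)^{1-\theta}\right)^l\le(Cp)^y2^{-l}.\]
The sum of these terms over $(j,l)$ with $y\ge x$ is at most $4(Cp)^x$. Their sum over $j\ge2$ is at most $Cp^2$, because $l<j$, and $l=0$ when $j=2$. All the claimed bounds now follow from Lemmas~\ref{lem:shrink} and~\ref{lem:count}.
\end{proof}

\section{Proof of Proposition~\ref{prop:fast}}
For rectangles $R\subset R'$, write $R\to R'$ if $[R\cup(A\cap R')]=R'$. This event depends only on $R'\setminus R$, so such events are independent along a nested sequence. For an $a\times b$ rectangle set
\[V(R)=\int_0^ah(qx)\,dx+\int_0^bh(qx)\,dx.\]
In this section, to \emph{scan} a side $u$ of length $b$ means to examine its lines $1,\dots,k$ in order, omitting $r$ sites at each end, until one of them contains an infection. If these sites have not been examined before, the scan stops at line $i$ with probability $P_i(z_u)$, where $z_u=q(b-2r)$. By Lemma~\ref{lem:single} we may then advance $u$ by $i$ lines. With probability $e^{-kz_u}$ the scan \emph{fails}.

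\begin{lemma}[Plain growth]\label{lem:plain}
If the dimensions of $R$ lie in $[3r,\ell]$ with $\ell\le2p^{-3}$, then some $\ell\times\ell$ square $R'$ satisfies $\bbP(R\to R')\ge p^Ce^{V(R)-V(R')}$.
\end{lemma}
\begin{proof}
Let $R'$ share the bottom left site of $R$. We prove the lower bound $p^2(\phi(R)/\phi(R'))^{C'}e^{V(R)-V(R')}$ by downward induction on $\phi(R)$. If $a,b\ge\ell-k$, two infections suffice. Otherwise we may assume that $a\le b$ and $a<\ell-k$, and we scan the right side. Advancing by $i$ lines increases $V$ by at least $ih(q(b+k))\ge ih(z_u)-C/b$, and it multiplies $\phi$ by at least $1+1/(2b)$. Since $\sum\pi_i=1$, the induction closes for $C'$ large.
\end{proof}

\begin{lemma}[Growth by groups]\label{lem:groups}
If $\kappa\le1/2$, some rectangle $R$ with dimensions in $[3r,M]$ satisfies $\bbP(\cI(R))\ge e^{cM-V(R)}$.
\end{lemma}
\begin{proof}
Let $Z$ attain $\kappa$, adding $k\sigma$ lines. By optimality, $Z$ lies in the added lines. Only a bounded part of $\bbQ$ or $\bbH$ is needed to infect a path across these lines. So, by Definition~\ref{def:rect}, a copy of $Z$ has the same effect at a corner, or along a side, of any large rectangle.

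Let $n=\lfloor\delta M\rfloor$ with $\delta>0$ small. Fill an $n\times n$ square using Lemma~\ref{lem:plain}, starting from a fully infected square of side $3r$, and then use $Z$ repeatedly, $n$ times. The dimensions stay in $[n,Cn]$, so each use multiplies $e^{-V}$ by at most $(Cnp)^\sigma$. In the quadrant case each use has probability at least $p^{|Z|}=(Mp)^\sigma$. In the half-plane case there are $cn$ disjoint positions, so it has probability at least $cnp^{|Z|}=cnp(Mp)^{\sigma-1}$, and $\sigma>1$. For $\delta$ small enough, each use therefore gains a factor $e$.
\end{proof}

For the rest of the section let $W=W_g$ with $g(x)=h(qx)$.

\begin{lemma}[Growth with blocking]\label{lem:blocking}
Let $p^{-1/2-\eps}\le\ell\le1/(\eps p)$, $\xi=\sqrt{qw(q\ell)/t_*}$ and $n=\lceil L/\xi\rceil$. Let $R_0$ have width $\ell$ and height in $[\ell,\ell+2n]$. Then there is a rectangle $R'\supset R_0$, with between $n$ and $n+C$ new lines and at least as many new columns as new rows, such that, uniformly in $R_0$,
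\[\bbP(R_0\to R')\ge\exp\left(W(R_0)-W(R')+(1-o(1))\xi n\right).\]
\end{lemma}
\begin{proof}
By Eq.~\eqref{eq:asymp} we have $c\ell^{-1/2}\le\xi\le Cp^\eps$, so $q$, $1/\ell$ and $(n/\ell)^2$ are all $o(\xi)$.

We explore $A$ through states $(R,S)$, where $S$ is a set of at most three sides, starting from $(R_0,\varnothing)$. All sites examined so far will lie in $R\cup F(R,S)$. In each step we choose $u\notin S$ uniformly at random and scan it. If the scan succeeds, we examine the sites added to the frame of $S$ by the advance of $u$. If it fails, we examine the corner zones between $u$ and the sides in $S$. We keep the following outcomes and abandon the exploration otherwise.
\begin{enumerate}
\item The scan succeeds and the further sites are healthy. We keep $S$.
\item The scan fails, the further sites are healthy and $|S|\le2$. We add $u$ to $S$.
\item The scan succeeds and exactly one further site is infected, on line $d$ of a side $v\in S$. We scan $u$ another $r$ times, after which Lemma~\ref{lem:single} lets us absorb this site. We then scan $v$, skipping its first $k-d$ lines, and remove $v$ from $S$.
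\item The scan fails and exactly one further site is infected, in $\Gamma_{uv}(R)$. We absorb it, which advances $u$ and $v$ by $d$ and $d'$ lines. We then scan $u$ and $v$, skipping their first $k-d$ and $k-d'$ lines respectively, and remove $v$ from $S$.
\end{enumerate}
In steps 3 and 4 all additional scans are required to succeed. Each released side then moves by more than $k$ lines. Its old buffer thus lies in the new rectangle, and its old corner zones lie in the new rectangle or the new frame. So the invariant is preserved and no site is examined twice. We stop once $n$ lines have been added, which takes at most $4n$ steps. Different histories are disjoint events, and a history ending at $R'$ implies $R_0\to R'$.

Let $\mu=\mu_{t_*}$, and evaluate $m$, $\alpha_d$, $w$ and $\eta=\xi me^{kz}$ at $z=q\ell$. The \emph{weight} of a step from $(R,S)$ to $(\tilde R,\tilde S)$ is its probability multiplied by
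\[\exp\left(W(\tilde R)-W(R)-\xi(\phi(\tilde R)-\phi(R))\right)\frac{\eta^{|\tilde S|}\mu(\tilde S)}{\eta^{|S|}\mu(S)}.\]
By Eq.~\eqref{eq:dW}, advancing $u$ by one line increases $W$ by $h(z_u)+O(1/\ell+n^2/\ell^2)=h(z_u)+o(\xi)$. Given $u$, the steps of the first kind therefore have total weight $1-m\xi+o(\xi)$. By Eq.~\eqref{eq:identities}, absorbing a site at depth $d$ and rescanning contributes a factor $(1+o(1))me^{kz}\alpha_d$. So, up to factors $1+o(1)$, the second kind and, for given $v$, the third and fourth kinds have total weights
\[m\xi\frac{\mu(S\cup\{u\})}{\mu(S)},\qquad\frac{mp}\xi\sum_d\alpha_d\frac{\mu(S\setminus\{v\})}{\mu(S)},\qquad\frac{mp}\xi\sum_{\Gamma}\alpha_d\alpha_{d'}\frac{\mu(S\setminus\{v\})}{\mu(S)}.\]
The first expression is also valid for $|S|=3$, since it then vanishes. As $qw=t_*\xi^2$, Eq.~\eqref{eq:matching} shows that the total weight of all steps is $1+o(\xi)$.

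It remains to control the shape. Denote the weights of the steps from $(R,S)$ by $\omega$. Let $Q$ denote the weights of the same steps from an $\ell\times\ell$ square with the same $S$, normalised to have sum one. Each weight is a product of boundedly many factors, so $\omega/Q=1+O(n/\ell)+o(\xi)$. Expanding $Q/\omega$ to second order gives
\[\sum Q^2/\omega=2-\sum\omega+o(\xi)=1+o(\xi).\]
Extend $\omega$ and $Q$ multiplicatively to histories. The probability measure $Q$ is invariant under rotation, so the set $\mathcal H$ of histories adding at least as many columns as rows has $Q(\mathcal H)\ge1/2$. The Cauchy--Schwarz inequality gives $1/4\le\omega(\mathcal H)(1+o(\xi))^{4n}$. There are $O(n^4)=e^{o(\xi n)}$ possible final rectangles, so the histories in $\mathcal H$ ending at one of them have total weight at least $e^{-o(\xi n)}$. The weights telescope and $\eta^{|S|}\mu(S)\le1$, so the lemma follows.
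\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fast}]
Let $P$ be the probability of $\cI(D)$ for a square $D$ of side $\ell_1=\lceil p^{-3}\rceil$, and note that $V(D)\le2\lambda/p$. If $\kappa\le1/2$, Lemmas~\ref{lem:groups} and~\ref{lem:plain} give $\log P\ge-2\lambda/p+cM$.

In general, use Lemma~\ref{lem:plain} to reach a square of side $\lceil p^{-1/2-\eps}\rceil$. Then apply Lemma~\ref{lem:blocking}, rotated if necessary, until the short side exceeds $1/(\eps p)$. This is possible because $n$ is non-decreasing in $\ell$, so the two dimensions never differ by more than $2n$. Finish with Lemma~\ref{lem:plain}. We have $W=V$ on squares and $|W-V|\le Cn^2/\ell\le CL^2$ after the last use of Lemma~\ref{lem:blocking}. Summing the gains $\xi n$ yields
\[\log P\ge-2\lambda/p+(2-o(1))I(p^{1/2-\eps},1/\eps).\]

We conclude as in \cite{AL}. Let $T=\ell_1/(p\sqrt P)\le e^{C/p}$. With high probability $\cI(D')$ holds for some translate $D'\subset[-T,T]^2$ of $D$, and every horizontal or vertical segment of $\ell_1$ sites in $[-2T,2T]^2$ contains an infection. Then $D'$ fills in time at most $\ell_1^2$, and an infected square infects its translate by a unit vector in time $C\ell_1$. Hence $\tau\le C\ell_1T$, so $\log\tau\le-\frac12\log P+C\log(1/p)$.
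\end{proof}

\section{Proof of Proposition~\ref{prop:slow}}
Choose a large constant $K$, then a small constant $\delta$, and then let $N$ be a large constant multiple of $M$. In this section $c$ and $C$ do not depend on these three choices, whereas $C'$ may. Let $t=t_*/(1+\eps)^2$ and $\mu=\mu_t$, so that $c\le\mu\le1$. Define $\Lambda$ by $e^{-kq\Lambda}=p^\theta$.

For $x\in[0,\Lambda]$ let $\bar x=x/(1-e^{-x/N})$, with $\bar 0=N$. This is a smooth version of $\max(x,N)$, lying between $\max(x,N)$ and $x+N$. With $z=q\bar x$, set
\[\rho(x)=q+\frac1{\bar x},\qquad H(x)=h(z),\qquad\xi(x)=\sqrt{\frac{qw(z)}t}+K\left(\frac M{\bar x}\right)^{3/2}e^{-kz/2},\]
\[g=H-(1+2\eps)\xi,\qquad W=W_g.\]

\begin{lemma}[Reduced cost]\label{lem:g}
On $[0,\Lambda]$ we have
\begin{equation}\label{eq:xi}
c\sqrt p\le\xi e^{kz}\le\delta,\qquad\rho\le Cp^{1/6}\xi,
\end{equation}
and $g$ is positive, decreasing and convex. For $a,b\in[0,\Lambda]$,
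\begin{align}
\label{eq:increment}\partial_aW(a,b)&\le H(b)-(1+3\eps/2)\,\xi(\min(a,b)),\\
\label{eq:total}W(a,\Lambda)&\ge2\lambda/p-2(1+4\eps)I(p^\theta,\infty)-C'M.
\end{align}
\end{lemma}
\begin{proof}
Since $w\ge-h'$, we have $\xi^2\ge c\rho e^{-kz}$. Together with $\rho e^{kz}\le C/M\le Cp^{1/3}$, this gives both lower bounds on $\xi$. For $z\ge1$ we have $\xi e^{kz}\le C(\sqrt p+Kp^{3\theta/2})p^{-\theta/2}=o(1)$. For $z\le1$ and $(d,d')\in\Gamma$, the number $\sigma=(d+d')/k$ satisfies $\theta\sigma\le1$, so $q\alpha_d\alpha_{d'}\le C(M/\bar x)^\sigma$. Also $q\alpha_d\le C/\bar x$. Taking $N/M$ large completes the proof of Eq.~\eqref{eq:xi}.

Next, $-H'\asymp\rho e^{-kz}$ and $H''\asymp\rho^2e^{-kz}$. For $z$ below a small constant this follows from
\[H''=(zh'+z^2h'')\left((\log\bar x)'\right)^2+zh'\,(\log\bar x)'',\qquad(\log\bar x)'\asymp\bar x^{-1},\qquad-(\log\bar x)''\asymp\bar x^{-2},\]
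since $zh'\to-1/k$ and $zh'+z^2h''\to0$. For larger $z$ it follows from Eq.~\eqref{eq:asymp}, because $\bar x-x$ and its derivatives are then smaller than any power of $p$. As $|\xi^{(i)}|\le C\rho^i\xi\le C\delta\rho^ie^{-kz}$ for $i\le2$, the functions $g,g',g''$ are within a factor $2$ of $H,H',H''$.

By Eq.~\eqref{eq:dW}, Eq.~\eqref{eq:increment} holds when $a\ge b$. If $0<b-a\le c/\rho(a)$, it holds because $\xi(b)\ge(1-\eps/4)\xi(a)$. If $b-a>c/\rho(a)$, it holds because the integral in Eq.~\eqref{eq:dW} is at least $ce^{-kq\bar a}\ge2\xi(a)$.

By Eq.~\eqref{eq:asymp}, $2\int_a^\Lambda g\le Cg(a)/q$. This is at most $(\Lambda-a)g(a)$ if $\Lambda-a\ge C/q$, and it is $O(M)$ otherwise. So $W(a,\Lambda)\ge2\int_0^\Lambda g-CM$. Now Eq.~\eqref{eq:total} follows from $\int_0^\infty h=\lambda$ and
\[\int_\Lambda^\infty h(qx)\,dx\le CM,\qquad\int_0^\Lambda(h(qx)-H(x))\,dx\le C\int_0^\infty\log\frac{\bar x}x\,dx\le CN,\]
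together with $\int_0^\Lambda\xi\le(1+\eps)I(p^\theta,\infty)+C'M$.
\end{proof}

For rectangles $R\subset D$, write $R\leadsto D$ if every rectangle $R'$ with $R\subset R'\subsetneq D$ admits a move with at most $r^2L^2$ leaves, all lying in $A\cap D\setminus R'$. This event is increasing, depends only on $D\setminus R$, and implies $R'\leadsto D$ for every intermediate $R'$.

\begin{lemma}[Local growth]\label{lem:local}
If $D$ has dimensions at most $\Lambda$, then $\bbP(R\leadsto D)\le p^{-C}e^{W(R)-W(D)}$.
\end{lemma}
\begin{proof}
Since $e^{kg(0)}\le1/p$, we may add at most $2r_1$ lines to $R$ and assume that it has the same type as $D$. For an $a\times b$ rectangle $R$, evaluate $\xi$, $\rho$ and $z$ at $\min(a,b)$. For a side $u$ of length $x$, set
\[z_u=q\bar x\ge z,\qquad\eta_u=\xi\,m(z_u)e^{kz_u}\ge c\sqrt p.\]
Adding a line changes $\log\eta_u$ by $O(\rho)$, which is $o(\xi)$. Call a side of $R$ \emph{active} if it does not lie on the corresponding side of $D$, and let $n(R)$ be the number of active sides. For a set $S$ of active sides, define
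\begin{align*}
\Pi(R,S)&=\bbP\left(R\leadsto D\mid A\cap F(R,S)=\varnothing\right),\\
\Phi(R,S)&=p^{-5n(R)}e^{W(R)-W(D)}\mu(S)\prod_{u\in S}\eta_u.
\end{align*}
We prove that $\Pi\le\Phi$ by downward induction on $\phi(R)$ and then on $|S|$. The lemma is the case $S=\varnothing$.

The inequality is trivial for $R=D$. If an active side is within distance $2k$ of the corresponding side of $D$, advance it all the way to get $R'$. Then $\Pi(R,S)\le\Phi(R',\varnothing)\le\Phi(R,S)$. We assume from now on that there is no such side.

\emph{Incomplete frames.} Let $R\subsetneq R'\subset D$, let $S'$ be a set of active sides of $R'$, and let $E$ contain all but $O(L^2)$ sites of $F(R',S')$. We claim that
\begin{equation}\label{eq:incomplete}
\bbP(R'\leadsto D\mid A\cap E=\varnothing)\le C\Phi(R',S'),
\end{equation}
and that $C$ can be replaced by $1+o(1)$ if $E$ contains the corner zones of this frame. We use induction on $|S'|$. If the missing sites in $D$ are healthy, the bound $\Phi(R',S')$ applies. If one of them, $x$, is infected, pass to $\hull{R'\cup\{x\}}$ and remove the advanced sides from $S'$. Relative to $\Phi(R',S')$, a site of the buffer of $v$ contributes at most $Cpe^{kh(z_v)}/\eta_v\le C\rho/\xi\le Cp^{1/6}$. By Eq.~\eqref{eq:asymp}, each of the boundedly many corner sites contributes at most $Cp\alpha_d\alpha_{d'}/\xi^2\le C$. This proves the claim.

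\emph{Case 1: some active side $u$ is not in $S$.} Examine the full lines $1,\dots,k$ of $u$ in order until an occupied one is found. A line is declared occupied if it contains an infection or if an independent coin says so. The coins are chosen so that each line is unoccupied with probability exactly $e^{-z_u}$. If line $i$ is the first occupied one, we advance $u$ by $i$ lines, which is allowed because $\leadsto$ is monotone in $R$. Write $m=m(z_u)$. We bound the contributions to $\Pi(R,S)/\Phi(R,S)$ of the four possible situations.

Suppose that $u$ advances and the sites added to the frame of $S$ are healthy. By Eq.~\eqref{eq:increment} this contributes at most
\[\sum_i\pi_i(z_u)e^{-(1+\eps)i\xi+o(\xi)}\le1-(1+\eps)m\xi+C\xi^2+o(\xi).\]
Suppose that no line is occupied and the corner zones between $u$ and $S$ are healthy. This contributes at most $e^{-kz_u}\Phi(R,S\cup\{u\})/\Phi(R,S)=m\xi\mu(S\cup\{u\})/\mu(S)$.

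In the other two situations, for some $v\in S$ adjacent to $u$, there is an infected site in the new part of the buffer of $v$ or in $\Gamma_{uv}(R)$. We take a union bound over this site and absorb it. This advances $v$, or both $u$ and $v$, and we examine the lines of each side so advanced once more.

Say that $v$ was advanced by $d$ lines. Its first $k-d$ lines are known to be healthy apart from $O(1)$ sites, and we use no coins there. Its next $d$ lines have not been examined. If one of these $k$ lines is occupied, we advance $v$ to the first such line and leave it out of the new set of sides. Otherwise we put it in this set. At the end we apply Eq.~\eqref{eq:incomplete}, whose constant is $1+o(1)$ unless a side was put back. Apart from the change of $\mu$, the side $v$ thus contributes a factor of at most
\[\frac{1+o(1)}{\eta_v}\left(Cpe^{(d+k)h(z_v)}+m(z_v)e^{kz_v}\alpha_d(z_v)+Ce^{dh(z_v)-dz_v}\eta_v\right)\le(1+o(1))\frac{\alpha_d(z)}\xi+Cs(z)^d=:\gamma_d,\]
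by Eqs.~\eqref{eq:identities} and~\eqref{eq:asymp} and $z_v\ge z$. If $u$ advanced by $i$ lines, the buffer of $v$ has $i$ new sites on each line. So, for given $v$, the two situations together contribute at most $(1+o(1))m\mu(S\setminus\{v\})/\mu(S)$ times
\[p\sum_d\gamma_d+p\xi\sum_\Gamma\gamma_d\gamma_{d'}\le(1+o(1))\frac{qw(z)}\xi+Cq(1+w(z))\le t\xi+C\xi^2+o(\xi).\]
Summing all contributions and using Eq.~\eqref{eq:matching}, we get
\[\Pi(R,S)/\Phi(R,S)\le1-\eps m\xi+C\xi^2+o(\xi)\le1,\]
since $\xi\le\delta$.

\emph{Case 2: $S$ consists of all active sides.} By Lemma~\ref{lem:single}, the move from $R$ provided by $R\leadsto D$ has $j\ge2$ leaves. It adds $O(L^2)$ lines. Let $R'$ be its result. A union bound and Eq.~\eqref{eq:incomplete} give
\begin{equation}\label{eq:stuck}
\frac{\Pi(R,S)}{\Phi(R,S)}\le C\sum_{\text{moves}}p^je^{W(R')-W(R)}\prod_{u\text{ advanced}}\eta_u^{-1}.
\end{equation}
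Since $R$ has the type of $D$, each move falls under (a), (b) or (c) of Proposition~\ref{prop:few}. Recall that $p^\theta=Mp$ and $M\ge p^{-1/3}$.

For (a), let the side $u$ have length $b$ and set $\ell=\min(\bar b,1/q)\ge N$. Then $e^{W(R')-W(R)}\le(C/(p\ell))^\sigma$. Splitting at $\sigma=5/2$, the sum of $p^je^{W(R')-W(R)}$ is at most
\[Cb\left(p^2(p\ell)^{-5/2}+\ell^{-1}\sum_{\sigma>5/2}(CM/\ell)^{\sigma-1}\right)\le C\frac{\bar b}\ell\left(\frac M\ell\right)^{3/2}\le\frac{C\eta_u}K,\]
because $\eta_u\ge K(M/\bar b)^{3/2}e^{kz_u/2}$.

For (b) and (c), set $\ell=\min(\bar a,\bar b,1/q)$. Again $e^{W(R')-W(R)}\le(C/(p\ell))^\sigma$, and each $\eta_u$ is at least $cK(M/\ell)^{3/2}$. Splitting at $\sigma=3$, the sum for (b) is at most
\[Cp^2(p\ell)^{-3}+C\sum_{\sigma>3}(CM/\ell)^\sigma\le C(M/\ell)^3.\]
The sum for (c) is at most $Cp^4$, while the product of the $\eta_u$ is at least $cp^2$. Altogether, the right-hand side of Eq.~\eqref{eq:stuck} is at most $C/K\le1$.
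\end{proof}

We now allow merges of large rectangles. Suppose that $R_1,\dots,R_n$ have dimensions at most $\Lambda$ and merge into an $a\times b$ rectangle. Then
\begin{equation}\label{eq:subadd}
W(\min(a,\Lambda),\min(b,\Lambda))\le\sum_iW(R_i)+C\log(1/p).
\end{equation}
To see this, concatenate optimal paths for the $R_i$ and a final segment with increment $(r,r)$, and truncate the two coordinates at $\min(a,\Lambda)$ and $\min(b,\Lambda)$. Along the $i$-th piece both coordinates are at least those of the original path of $R_i$, and $g$ is positive and decreasing.

\begin{lemma}[Filling a rectangle]\label{lem:fill}
If $D$ has dimensions at most $\Lambda$, then $\bbP(\cI(D))\le p^{-C}e^{-W(D)}$. If moreover $\phi(D)\ge L$, then $\bbP(\cI(D))\le e^{-W(D)-L}$.
\end{lemma}
\begin{proof}
We have $e^{W(D)}\le(C/(Np))^{\phi(D)/k}$. If $\phi(D)\le2L^3$, Eq.~\eqref{eq:small} therefore gives
\begin{equation}\label{eq:base}
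\bbP(\cI(D))\le p^{-C}(CM/N)^{\phi(D)/k}e^{-W(D)}\le p^{-C}e^{-W(D)-2\phi(D)},
\end{equation}
which implies both claims.

For larger $D$ we use induction. Take a tree with root $D$ and leaves in $A$. Descend through children with maximal $\phi$ until the first node $R$ that has $\phi(R)\le2L^3$ or has two children with $\phi\ge L$. Possibly $R=D$. Each step of the descent decreases $\phi$ by at most $r^2L+2r$, so $\phi(R)\ge L^3$.

We claim that $R\leadsto D$. Given $R\subset R'\subsetneq D$, consider the lowest ancestor of $R$ not contained in $R'$. Let $Y$ be the set of leaves below its children off the descent path, so that $|Y|\le r^2L^2$. The component of $R'$ in $[R'\cup Y]$ contains this ancestor. Run the rectangles process from $R'$ and the sites of $Y\setminus R'$. Since $R'$ is too large to be contained in a rectangle generated by $Y$, it must take part in a merge. The first such merge is the required move.

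The event $R\leadsto D$ is independent of $A\cap R$, and there are at most $p^{-C}$ choices for $R$ and its children. By Lemma~\ref{lem:local} and Eq.~\eqref{eq:base}, the case $\phi(R)\le2L^3$ has probability at most $p^{-C}e^{-W(D)-2L^3}$. In the other case the events $\cI(R_i)$ for the children of $R$ have disjoint witnesses. By the van den Berg--Kesten inequality \cite{BK}, this has probability at most $\prod_i\bbP(\cI(R_i))$. The induction hypothesis, Eq.~\eqref{eq:subadd} and Lemma~\ref{lem:local} then bound this case by $p^{-C}e^{-W(D)-2L}$. The sum of the two bounds is at most $e^{-W(D)-L}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:slow}]
If $\tau\le T$, then the origin lies in the root $D$ of a tree with leaves in $A\cap[-rT,rT]^2$. If $\phi(D)<L$, there is an infection within distance $L$ of the origin, which has probability $o(1)$. By Lemma~\ref{lem:fill}, the case in which $\phi(D)\ge L$ and $D$ has dimensions at most $\Lambda$ has probability at most $p^{-C}e^{-L}=o(1)$.

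Otherwise some node has a dimension larger than $\Lambda$ while none of its children does. By the van den Berg--Kesten inequality, Lemma~\ref{lem:fill} and Eq.~\eqref{eq:subadd}, this has probability at most $T^2p^{-C}e^{-W_*}$, where $W_*=\min_aW(a,\Lambda)$. Hence $\log\tau\ge W_*/2-C\log(1/p)$ with high probability, and Eq.~\eqref{eq:total} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{th:examples} and examples}\label{sec:examples}
\begin{proof}[Proof of Theorem~\ref{th:examples}]
Write $\kappa_0=1-\beta=(j-1)/(n-1)$ with integers $2\le j<n$, and let $X=\{0,n\}\times\{1,\dots,j\}$. Add to the Frob\"ose family the rules $X-x$ for $x\in\hull X\setminus X$, and their rotations. In words, two parallel segments of $j$ sites facing each other at distance $n$ infect everything between them. This family is rectangular and has $k=1$. One of the segments advances $\bbH$ by $n$ lines, so $\kappa\le\kappa_0$. By Theorem~\ref{th:main}(iii) it suffices to prove that $\kappa\ge\kappa_0$.

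Run the rectangles process, giving priority to merges of two intersecting or adjacent rectangles. Any other merge then involves exactly two rectangles, each containing one segment of a copy of $X$. Put $\|R\|=\phi(R)-1$. A merge of the first kind has $\|R\|\le\|R_1\|+\|R_2\|$. A merge of the second kind has $\|R_1\|,\|R_2\|\ge j$ and $\|R\|\le\|R_1\|+\|R_2\|+n-j$.

The function $\nu(x)=\min(x,j+\kappa_0(x-j))$ is increasing and subadditive. For $x,y\ge j$ it satisfies
\[\nu(x)+\nu(y)-\nu(x+y+n-j)=1-\kappa_0\ge0.\]
By induction, each finite rectangle $R$ in the process has at least $\nu(\|R\|)$ leaves. When it merges with a quadrant or half-plane, the gain is $\sigma\le\|R\|$ for the first kind of merge, and $\sigma\le\|R\|+n-j$ with $\|R\|\ge j$ for the second. In both cases $\nu(\|R\|)\ge1+\kappa_0(\sigma-1)$. Summing over moves shows that all ratios in Eq.~\eqref{eq:kappa} are at least $\kappa_0$.
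\end{proof}

We finish with the classical models. Fix an integer $k\ge1$ and $\gamma\in[1,\infty]$, and add to the Frob\"ose family rules making any two sites at $\ell^\gamma$-distance at most $k$ infect the smallest rectangle containing them. The choices $(k,\gamma)=(1,1)$, $(2,1)$ and $(1,\infty)$ have the same closure, and hence the same parameters, as the Frob\"ose, two-neighbour and modified models. The reach is $k$ and $\Gamma$ consists of the pairs with $\|(d,d')\|_\gamma\le k$.

The projections of the leaves of a tree onto either axis have gaps of at most $k$. So advancing $\bbH$ by $a$ lines requires $|Z|\ge a/k$, and advancing $\bbQ$ by $(a,b)$ requires $|Z|\ge\max(a,b)/k$. Thus $\kappa\ge1/2$. As the infimum is attained, equality requires a set $Z$ whose two projections are both $\{k,2k,\dots,|Z|k\}$. Such a set admits a first merge only if $\|(k,k)\|_\gamma\le k$. Hence the family is in class (ii) if $\gamma=\infty$ and in class (i) otherwise.

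For the Frob\"ose model $w=1/(e^z-1)$, so $\int_0^\infty\sqrt w=\pi$. For the two-neighbour model $\Gamma=\{(1,1)\}$ and
\[w=\frac{s^2(1+s)(2+3s)}{(1+2s)^2},\qquad-\frac{dz}{ds}=\frac{1+2s}{s(1+s)(1+s+s^2)}.\]
The substitution $u=1/(1+s)$ gives Eq.~\eqref{eq:2n}.

\begin{thebibliography}{99}
\bibitem{AL} M.~Aizenman and J.~L.~Lebowitz, \emph{Metastability effects in bootstrap percolation}, J. Phys. A \textbf{21} (1988), 3801--3813.
\bibitem{BK} J.~van den Berg and H.~Kesten, \emph{Inequalities with applications to percolation and reliability}, J. Appl. Probab. \textbf{22} (1985), 556--569.
\bibitem{BDMS} B.~Bollob\'as, H.~Duminil-Copin, R.~Morris and P.~Smith, \emph{Universality for two-dimensional critical cellular automata}, Proc. Lond. Math. Soc. (3) \textbf{126} (2023), 620--703.
\bibitem{DCH} H.~Duminil-Copin and I.~Hartarsky, \emph{Sharp metastability transition for two-dimensional bootstrap percolation with symmetric isotropic threshold rules}, arXiv:2303.13920.
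\bibitem{GH} J.~Gravner and A.~E.~Holroyd, \emph{Slow convergence in bootstrap percolation}, Ann. Appl. Probab. \textbf{18} (2008), 909--928.
\bibitem{GHM} J.~Gravner, A.~E.~Holroyd and R.~Morris, \emph{A sharper threshold for bootstrap percolation in two dimensions}, Probab. Theory Related Fields \textbf{153} (2012), 1--23.
\bibitem{Har} I.~Hartarsky, \emph{Sensitive bootstrap percolation second term}, Electron. Commun. Probab. \textbf{28} (2023), article 29, 1--7.
\bibitem{HMT} I.~Hartarsky, C.~Maura and A.~Teixeira, \emph{Locality for modified two-neighbour bootstrap percolation}, arXiv:2612.27602.
\bibitem{HM} I.~Hartarsky and R.~Morris, \emph{The second term for two-neighbour bootstrap percolation in two dimensions}, Trans. Amer. Math. Soc. \textbf{372} (2019), 6465--6505.
\bibitem{HT} I.~Hartarsky and A.~Teixeira, \emph{Bootstrap percolation is local}, arXiv:2404.07903.
\bibitem{HL} O.~J.~Heilmann and E.~H.~Lieb, \emph{Theory of monomer-dimer systems}, Comm. Math. Phys. \textbf{25} (1972), 190--232.
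\bibitem{Hol} A.~E.~Holroyd, \emph{Sharp metastability threshold for two-dimensional bootstrap percolation}, Probab. Theory Related Fields \textbf{125} (2003), 195--224.
\bibitem{HLR} A.~E.~Holroyd, T.~M.~Liggett and D.~Romik, \emph{Integrals, partitions, and cellular automata}, Trans. Amer. Math. Soc. \textbf{356} (2004), 3349--3368.
\end{thebibliography}

\end{document}
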